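\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\ot}{\otimes}
\newcommand{\tr}{\triangleright}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\BB}{\mathbf B}
\newcommand{\hh}{[[\hbar]]}
\newcommand{\Lie}{\mathrm{Lie}^c}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{\bf Quantum groupoids over complex manifolds\\ and algebraic varieties}
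\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We quantize holomorphic and algebraic Lie bialgebroids. On any complex manifold or smooth variety $P$ of characteristic zero, every Lie bialgebroid is the classical limit of a twisted sheaf of quantum groupoids. The twisting can be removed whenever $H^2_{dR}(P)\to H^2(P,\cO)$ is onto. In particular, every Lie bialgebroid on a compact K\"ahler manifold or a smooth proper variety is quantized by a sheaf of Hopf algebroids. The quantization is functorial, and its base depends only on the underlying Poisson structure.
\end{abstract}

\noindent{\bf Groupo\"{\i}des quantiques sur les vari\'et\'es complexes et alg\'ebriques}

\medskip\noindent{\bf Version fran\c caise abr\'eg\'ee.}
Soit $P$ une vari\'et\'e complexe, ou une vari\'et\'e alg\'ebrique lisse en caract\'eristique nulle. Nous construisons des quantifications locales qui se recollent \`a des automorphismes int\'erieurs pr\`es, puis nous corrigeons ce d\'efaut par une classe de de Rham.

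\smallskip\noindent{\bf Th\'eor\`eme A.} {\em Toute big\'ebro\"{\i}de de Lie sur $P$ est la limite classique d'un groupo\"{\i}de quantique tordu.}

\smallskip\noindent{\bf Th\'eor\`eme B.} {\em Si $H^2_{dR}(P)\to H^2(P,\cO)$ est surjective, on peut le choisir non tordu.}

\smallskip\noindent{\bf Th\'eor\`eme C.} {\em C'est le cas si $P$ est k\"ahl\'erienne compacte, ou propre et lisse.}

\section{Introduction}

Lie bialgebras and Poisson manifolds are the two basic examples of Lie bialgebroids \cite{MX}. Xu \cite{X1,X2} identified the corresponding quantum object. It is a quantum groupoid, that is, a deformation of the enveloping algebra $UA$ of a Lie algebroid as a Hopf algebroid. He showed that its classical limit is a Lie bialgebroid, conjectured that all Lie bialgebroids arise in this way, and proved this for the regular triangular ones. Calaque \cite{C} removed the regularity assumption. Over a point, the conjecture is the theorem of Etingof and Kazhdan \cite{EK}.

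Over a complex manifold or an algebraic variety there is a second difficulty: local quantizations have to be glued without partitions of unity. For a Poisson structure, the general theory produces an algebroid stack \cite{K,Y}, and it produces a sheaf of algebras under hypotheses of Hodge type \cite{NT,BK,CH}. The closest earlier work is that of Calaque and Halbout \cite{CH}, who treat in this way any Poisson bivector of a sheaf of Lie algebroids. This is the triangular case. Their method transports the bivector along a formality morphism, and a general Lie bialgebroid has no such bivector.

In this paper we treat arbitrary Lie bialgebroids. We show that each of them is quantized by a twisted quantum groupoid, whose base is an algebroid stack (Theorem A). No hypothesis on the Lie bialgebroid or on the cohomology of the base $P$ is needed. We then obtain a true sheaf of Hopf algebroids when $H^2_{dR}(P)\to H^2(P,\cO)$ is onto (Theorem B). This covers all compact K\"ahler manifolds, and all smooth proper varieties with their Zariski topology (Theorem C). The condition does not involve $A$. Thus the higher cohomology of $A$ and of its tensor powers never prevents quantization. For a $C^\infty$ manifold, the local step (Proposition \ref{local}) already gives Xu's conjecture in its original form.

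The idea is to let the differential Gerstenhaber algebra $\wedge A$ act, up to homotopy, on a star product $R_\hbar$, and to form $R_\hbar\ot^{L}_{\wedge A}R_\hbar$. We use a model for this which involves no connection and no coordinates. Its only choice is a Maurer--Cartan element, and the dependence on that choice can be computed exactly. This is what makes gluing possible.

Several ingredients come from earlier work. The one deep input is Etingof--Kazhdan quantization, in the form given by Pulmann and \v Severa \cite{PS}. Its application to Hochschild cochains is due to Tamarkin \cite{T}, and Proposition \ref{span} is a strict version of the formality theorem of Dolgushev, Tamarkin and Tsygan \cite{DTT}, proved by their method. Two-sided bar constructions over brace algebras were used by Safronov \cite{S} to quantize coisotropic intersections. The removal of the twisting adapts Fedosov's method \cite{F}, as used in \cite{NT,BK}.

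\section{Sheaves of Hopf algebroids}

Throughout, $P$ is a complex manifold ($k=\mathbb C$), a smooth separated variety over a field $k$ of characteristic zero, or a $C^\infty$ manifold ($k=\mathbb R$). Its structure sheaf is $\cO$. Tensor products of $k\hh$-modules are $\hbar$-adically completed.

A Lie bialgebroid is a Lie algebroid $A$ of finite rank, with anchor $\rho$, together with a Lie algebroid structure on $A^*$ whose differential $\delta$ is a derivation of the Schouten bracket of $\wedge A$. By \cite{MX,KS}, the formula $[\pi,f]=\rho(\delta f)$ defines a Poisson bivector $\pi$ on $P$, and
\begin{equation}\label{anchor}
\rho(\delta v)=[\pi,\rho(v)],\qquad v\in\wedge A .
\end{equation}
We say that $(A,\delta)$ lies over $\pi$. A morphism is a morphism of Lie algebroids over the identity of $P$ that commutes with $\delta$.

As in \cite{X1}, a Hopf algebroid $(H,R)$ need not have an antipode. It has a homomorphism $\alpha:R\to H$ and an antihomomorphism $\beta:R\to H$ with commuting images, which make $H$ a bimodule by $a\cdot h\cdot b=\alpha(a)\beta(b)h$. It also has a coassociative coproduct $\Delta:H\to H\ot_RH$ with counit $\epsilon:H\to R$. Both are unital bimodule maps, and
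\begin{equation}\label{tak}
\Delta(h)\bigl(\beta(a)\ot1-1\ot\alpha(a)\bigr)=0,\qquad \Delta(h_1h_2)=\Delta(h_1)\Delta(h_2).
\end{equation}
The sheaf $(UA,\cO)$ is an example, with $\alpha=\beta$ and with the sections of $A$ primitive.

\begin{defi}
A quantum groupoid on $P$ is a sheaf $(\cH,\cR)$ of Hopf algebroids over $k\hh$, with an identification of its reduction modulo $\hbar$ with some $(UA,\cO)$. Locally, $\cR$ must be $\cO\hh$ with a star product, and $\cH$ must be $UA\hh$ as a sheaf of $k\hh$-modules. It quantizes $(A,\delta)$ if, for local lifts $\tilde f$ of $f\in\cO$ and $\tilde X$ of $X\in A$, one has modulo $\hbar$
\begin{equation}\label{limit}
\delta f=\frac{\alpha\tilde f-\beta\tilde f}{\hbar},\qquad
\delta X=\Delta^1X-\Delta^1_{op}X,\quad\text{where }\
\Delta^1X=\frac{\Delta\tilde X-\tilde X\ot1-1\ot\tilde X}{\hbar}.
\end{equation}
\end{defi}

These are Xu's formulas, with $Y\wedge Z=Y\ot Z-Z\ot Y$. They do not depend on the lifts.

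For $a\in1+\hbar\cR$, let $\Ad a$ act on $\cR$ as conjugation by $a$, and on $\cH$ as conjugation by $\alpha(a)\beta(a)^{-1}$. This is an action by automorphisms of the quantum groupoid. Compatibility with $\alpha$ and $\beta$ is immediate. For $\Delta$, use \eqref{tak} and $\Delta(\alpha(a)\beta(b))=\alpha(a)\ot\beta(b)$. For $\epsilon$, use $\epsilon(h\alpha(a))=\epsilon(h\beta(a))$, which follows by applying $\epsilon\ot\epsilon$ to \eqref{tak}. The infinitesimal action on $\cH$ is $\ad x=[\alpha(x)-\beta(x),\,\cdot\,]$.

\begin{defi}
A twisted quantum groupoid on $P$ consists of an ordered open cover $(D_i)$, quantum groupoids $(\cH_i,\cR_i)$ deforming $UA|_{D_i}$, isomorphisms $g_{ij}:(\cH_j,\cR_j)\to(\cH_i,\cR_i)$ over $D_{ij}$ equal to the identity modulo $\hbar$, and sections $a_{ijk}$ of $1+\hbar\cR_i$ over $D_{ijk}$, such that for increasing indices
\begin{equation}\label{twist}
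g_{ij}g_{jk}=(\Ad a_{ijk})\,g_{ik},\qquad a_{ijk}a_{ikl}=g_{ij}(a_{jkl})\,a_{ijl}.
\end{equation}
It quantizes $(A,\delta)$ if each $(\cH_i,\cR_i)$ does. Its base is the datum $(\cR_i,g_{ij},a_{ijk})$.
\end{defi}

A morphism over a fixed base is a family of morphisms that are the identity on the $\cR_i$ and commute with the $g_{ij}$.

\medskip\noindent{\bf Example.}
The base is an algebroid stack deformation of $\cO$, as in \cite{K,CH}. Conversely, given such a deformation, Theorem A of \cite{X1} makes the differential operators on $\cR_i$ into a quantum groupoid. There $\alpha(a)\beta(a)^{-1}$ is the operator $f\mapsto afa^{-1}$. Hence \eqref{twist} holds, and one obtains a twisted quantization of $(TP,T^*P)$.

\section{Bar constructions and Hochschild cochains}

In this section all objects are differential graded (dg), and brackets and commutators are graded. The shift $s$ lowers degrees by one.

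We use the following theorem of \cite{PS}, which extends \cite{EK}. {\em There are universal formulas over $\mathbb Q$ (a morphism of props) which turn a Poisson Hopf algebra into a Hopf algebra on the same object, with the same unit and counit. Each new operation is a formal series whose $n$-th term is a finite combination of composites of the old operations containing $n$ brackets. Its leading term is the old operation. The new commutator is the bracket, up to terms with at least two brackets.}

Call a Hopf algebra or a Poisson Hopf algebra {\em filtered} if it has an exhaustive filtration $k=F_0\subset F_1\subset\cdots$ which all operations respect, and which the commutator, respectively the bracket, lowers by one.

\begin{lem}\label{ek}
These formulas give an isomorphism from the category of filtered Poisson Hopf algebras to that of filtered Hopf algebras. Its inverse is also given by universal formulas. The filtered complex and the associated graded Hopf algebra are unchanged.
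\end{lem}

\begin{proof}
The argument is that of Enriquez and Etingof \cite{EE}. Filter the prop of Hopf algebras by the powers of the ideal generated by the commutator. The associated graded prop is generated by a Poisson Hopf structure, so it is a quotient of the prop of Poisson Hopf algebras. Quantization gives a left inverse to this quotient map. Hence quantization is an isomorphism of the completed props. On a filtered object, a term with $n$ brackets or commutators lowers the filtration by $n$, so all the series are locally finite.
\end{proof}

Let $T^cW=\bigoplus_{n\ge0}W^{\ot n}$ be the coalgebra of words $[w_1|\cdots|w_n]$, with deconcatenation, and let $\pr:T^cW\to W$ be the projection. It is the cofree conilpotent coalgebra on $W$. A {\em bar bialgebra} is a dg bialgebra with this coalgebra, that is, a $B_\infty$-structure \cite{GJ}. Its product and differential are determined by their composites with $\pr$. It is a filtered Hopf algebra for the length of words, with the shuffle product on the associated graded. Its primitive elements, the letters $W$, form a dg Lie algebra. A morphism is {\em strict} if it acts letter by letter.

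\medskip\noindent{\bf Example (Gerstenhaber algebras).}
Let $V$ be a dg Gerstenhaber algebra, not necessarily unital. Then $T^c(sV)$ is a filtered Poisson Hopf algebra, with the shuffle product and with
\[
d[sv]=[s\,dv],\qquad \pr d[su|sv]=(-1)^{|u|}s(uv),\qquad \pr\{x,y\}=[\pr x,\pr y].
\]
Here $\pr d$ vanishes on longer words. Apply Lemma \ref{ek}. The map $\pr$ induces a coalgebra map from the result to $T^c(sV)$, which is bijective because it is so on the associated graded. It is the identity on words of length at most two. We obtain a bar bialgebra $\BB V$, and morphisms of Gerstenhaber algebras induce strict morphisms. The first two formulas above still hold in $\BB V$. The commutator of two letters is their bracket in $sV$, since the higher terms lie in $F_0\cap\ker\epsilon=0$. A derivation of $V$ acts letter by letter as a derivation and coderivation of $\BB V$, because the formulas are universal.

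\begin{lem}\label{inner}
Let $V$ be unital with zero differential, and let $x\in sV$. The commutator with $x$ in $\BB V$ is the derivation that applies $[x,\cdot\,]$ letter by letter.
\end{lem}

\begin{proof}
Let $c_x$ be the commutator and $l_x$ the letterwise derivation, and put $e_x=c_x-l_x$. Since $l_x$ corresponds to $\{x,\cdot\,\}$, the operator $e_x$ consists of terms with at least two brackets. It therefore lowers the length. We have $[c_x,c_y]=[l_x,c_y]=[c_x,l_y]=c_{[x,y]}$ and $[l_x,l_y]=l_{[x,y]}$, so $[e_x,e_y]=-e_{[x,y]}$.

Tensor $V$ with the polyvector fields of $k[t]$, and put $n=s(t\partial_t)$. Then $[n,tx]=tx$, so $e_{tx}=-[e_n,e_{tx}]$. By iteration, $e_{tx}$ lowers the length by an arbitrary amount, and so it is zero. Now restrict to $V[t]$ and set $t=1$.
\end{proof}

Call an open set $D\subset P$ {\em small} if it lies in a coordinate ball (complex case) or is affine (algebraic case). In the $C^\infty$ case every open set is small. The sections over a small $D$ of a vector bundle on $P$ form a finitely generated projective module over $R=\cO(D)$; in the complex case this is because bundles on a ball are trivial. Let $L$ be the module of vector fields on $D$, and let $\cT=\wedge_RL$.

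\medskip\noindent{\bf Example (Hochschild cochains).}
Let $\fd^{n-1}$, for $n\ge0$, be the space of polydifferential operators on $D$ with $n$ arguments that vanish when an argument is $1$. We view them as maps $(sR)^{\ot n}\to sR$. Thus $\fd^{-1}=sR$ and $sL\subset\fd^0$. Write $x\{y_1,\dots,y_n\}$ for the sum of all order-preserving insertions of the $y_i$ into $x$, with Koszul signs. Then $T^c\fd$ is a bar bialgebra \cite{GJ} with
\[
\pr\bigl([x]\cdot[y_1|\cdots|y_n]\bigr)=x\{y_1,\dots,y_n\},
\]
and with $\pr(uv)=0$ if $u$ has length at least two. Its differential is the commutator with the cochain $\mu(sa,sb)=s(ab)$. The nonzero components of the differential are
\begin{equation}\label{hoch}
\pr d[x]=\mu\{x\}-(-1)^{|x|}x\{\mu\},\qquad \pr d[x|y]=\mu\{x,y\}.
\end{equation}

\begin{pro}\label{span}
There are a bar bialgebra $T^c\fg$ and strict morphisms
\[
\BB\cT\xleftarrow{\ p\ }T^c\fg\xrightarrow{\ \psi\ }T^c\fd,
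\]
all compatible with restriction to smaller small open sets, such that:
\begin{enumerate}
\item $p:\fg\to s\cT$ is a surjective quasi-isomorphism;
\item $\psi z=pz$ in $sR\oplus sL$, for each cocycle $z\in\fg$ of degree $-1$ or $0$.
\end{enumerate}
\end{pro}

\begin{proof}
{\em Step 1: bar and cobar constructions.}
Let $\Lie W$ be the cofree conilpotent Lie coalgebra, that is, nonempty words $\langle w_1|\cdots|w_n\rangle$ modulo shuffles. The indecomposables of a filtered Poisson Hopf algebra $F$ form a conilpotent dg Lie bialgebra $\fl$. For any such Lie bialgebra, $C(\fl)=\Sym^{\ge1}(s^{-1}\fl)$ is a dg Gerstenhaber algebra, with the Chevalley--Eilenberg differential of the cobracket.

Morphisms $F\to T^c(sV)$, morphisms $\fl\to\Lie(sV)$ and morphisms $C(\fl)\to V$ correspond bijectively. Without brackets, this is the Milnor--Moore theorem together with the bar--cobar adjunction. The failure of a morphism to preserve brackets is primitive, by induction on the filtration. It therefore vanishes as soon as its image under $\pr$ does, and in all three cases the condition is that $\fl\to sV$ be a Lie morphism.

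We also use Koszul duality for commutative and Lie algebras \cite[Ch.~11]{LV}. It says that $C(\Lie(sV))\to V$ is a quasi-isomorphism, and that so is $W\to sC(\Lie W)$, for any differential on the Lie coalgebra $\Lie W$.

Now let $F$ be the Poisson Hopf algebra that corresponds to $T^c\fd$ under Lemma \ref{ek}, and let $\fl$ be its indecomposables. The convolution logarithm of the identity of $F$ gives a natural filtered section $\fl\to F$. Its composite with $\pr$ induces a map of Lie coalgebras $\fl\to\Lie\fd$. This is bijective on the associated graded, and we use it as an identification. The components of the differential and bracket of $\Lie\fd$ are then combinations of iterated insertions of the arguments, each used once, and of copies of $\mu$. The coefficients are rational numbers independent of $D$ and $P$.

\smallskip{\em Step 2: a common subobject.}
Let $\xi\subset\Lie(s\cT)$ be spanned by the words with letters in $sR\oplus sL$ and at most one letter in $sL$. It is a dg Lie sub-bialgebra. We claim that the inclusion $\xi\subset\Lie\fd=\fl$ preserves the differential and the bracket.

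It suffices to compare their images under $\pr$. We omit $s$, and write $f,g,h$ for functions and $X,Y$ for vector fields. Modulo shuffles, the vector field in a word can be moved to the front. Since $\fd$ lies in degrees $\ge-1$, only words with at most two functions matter for $d$, and only pairs of words with at most one function in all matter for the bracket.

On letters the structures agree. They also agree on $\langle f|g\rangle$ and $\langle X|f\rangle$, by \eqref{hoch}. Indeed, our identification alters these two words only by elements of $\fd^{-1}$, which are cocycles. Two components remain, and both must be shown to vanish:
\[
m(X,f,g)=\pr d\langle X|f|g\rangle=c_1X(f)g+c_2fX(g),
\]
\[
l(X;Y,f)=\pr[X,\langle Y|f\rangle]=c_3XYf+c_4YXf .
\]
The $c_i$ are universal constants, by Step 1. The identity $\pr d^2\langle X|f|g|h\rangle=0$ reads
\[
0=m(X,f,g)h-m(fX,g,h)+m(X,fg,h)-m(X,f,gh)=c_1X(f)gh-c_2fgX(h).
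\]
Testing on the plane gives $c_1=c_2=0$. Next, $[X,\cdot\,]$ is a coderivation that commutes with $d$. On $\langle Y|f|g\rangle$ this gives
\[
0=l(X;Y,fg)-l(X;fY,g)-l(X;Y,f)g=(c_3+c_4)Y(f)X(g)+c_4X(f)Y(g).
\]
Hence $c_3=c_4=0$, and the claim is proved.

\smallskip{\em Step 3: $C(\xi)\to\cT$ is a surjective quasi-isomorphism.}
It is onto because $R$ and $L$ generate $\cT$. Grade both sides by the number of vector fields. In weights $0$ and $1$, the complex $C(\xi)$ coincides with $C(\Lie(s\cT))$. So these two parts, say $\tilde R$ and $\tilde L$, resolve $R$ and $L[-1]$.

The part of weight $n\ge1$ is the $n$-th symmetric power of the semifree module $\tilde L$ over $k\oplus\tilde R$. Its cohomology is unchanged by extension of scalars to $k\oplus R\cong k\times R$. After this extension, $\tilde L$ is a free resolution of the projective module $L[-1]$, and so is homotopy equivalent to it. The cohomology in weight $n$ is therefore $\wedge^n_RL$.

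\smallskip{\em Step 4: a fibre product.}
Put $E=C(\fl)$. Step 2 gives a morphism $\BB C(\xi)\to\BB E$. The identity of $E$ gives $F\to T^c(sE)$, and hence, by Lemma \ref{ek}, a morphism $T^c\fd\to\BB E$. The latter need not be strict, but it is a quasi-isomorphism on letters, by Step 1.

In the category of conilpotent coalgebras, the product of $T^cW$ and $T^cW'$ is $T^c(W\oplus W')$. Form the fibre product of
\[
\BB C(\xi)\times T^c\fd\longrightarrow\BB(E\times E)\longleftarrow\BB(E[t,dt]),
\]
where the second map is evaluation at $t=0,1$. Linear interpolation splits $E[t,dt]$ naturally as $(E\times E)\oplus N$, with $N$ the kernel of evaluation. Since the second map is strict, the fibre product of graded coalgebras is $T^c\fg$ with $\fg=sC(\xi)\oplus\fd\oplus sN$. By the universal property it has a unique product and differential compatible with the projections. The projections to $\BB C(\xi)$ and $T^c\fd$ are strict. Let $\psi$ be the second one, and let $p$ be the first one followed by $\BB C(\xi)\to\BB\cT$.

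As a complex, $\fg$ is the homotopy fibre product of $sC(\xi)\to sE\leftarrow\fd$. The right arrow is a quasi-isomorphism, so Step 3 gives (1). Each $v\in sR\oplus sL$, with the constant path, defines a cocycle of $\fg$ which both $p$ and $\psi$ send to $v$. Any other cocycle over $v$ differs from it by a coboundary, and $\fd$ has no nonzero coboundaries in degrees $\le0$. This gives (2). Every step commutes with restriction.
\end{proof}

\section{Local quantum groupoids}

Fix a Poisson structure $\pi$ and a small open set $D$. The kernel $\fk$ of $p:\fg\to s\cT$ is an acyclic dg Lie ideal. A {\em lift} of $\pi$ is an element $\gamma\in\hbar\fg^1\hh$ with
\[
d\gamma+\tfrac12[\gamma,\gamma]=0,\qquad p\gamma=\hbar\,s\pi .
\]
Lifts exist, since the obstruction at each order is a cocycle in $\fk^2$. Fix one. Then $\mu+\psi\gamma$ is a star product $*$ with unit $1$. Write $R_\gamma=(R\hh,*)$.

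Let $(A,\delta)$ lie over $\pi$, and put
\[
\Lambda=\wedge_RA(D),\qquad W=s\Lambda\times_{s\cT}\fg .
\]
Then $W\to s\Lambda$ is a surjective quasi-isomorphism with kernel $\fk$. The maps $\BB\Lambda\to\BB\cT\leftarrow T^c\fg$ are strict, so $T^cW$ is a sub-bialgebra of $\BB\Lambda\times T^c\fg$. Give $\BB\Lambda\hh$ the differential $d+\hbar\delta$, with $\delta$ acting letter by letter, and give $T^c\fg\hh$ the differential $d+[\gamma,\cdot\,]$. By \eqref{anchor} and Lemma \ref{inner}, they cover the same differential of $\BB\cT\hh$. They therefore make
\[
K=T^cW\hh
\]
a dg bialgebra. From now on $d$ denotes its differential, and $d_0$ is the reduction of $d$ modulo $\hbar$. The induced map $\psi:K\to T^c\fd\hh$ carries $d$ to the differential \eqref{hoch} of the product $*$.

For $x\in K$, let $\tau(x)\in R_\gamma$ be the component of $\pr\psi x$ with no arguments. Let $x\tr a$ be $\epsilon(x)a$ plus the value on $a$ of the component with one argument. We write $x'\ot x''$ for the coproduct of $x$. The components of \eqref{hoch} with no argument and with one argument give
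\begin{equation}\label{dtau}
\tau(dx)=\tau(x')*\tau(x''),\qquad (dx)\tr a=\tau(x')*(x''\tr a)-(x'\tr a)*\tau(x'').
\end{equation}

The words with letters of degree $\ge0$ form a dg sub-bialgebra $K^{\ge}$. Let $K^\flat=T^cW^0\hh$ be its part of degree zero, and put $K^+=K^\flat\cap\ker d$. The letters of $K^\flat$ map to operators with one argument. The product formula of $T^c\fd$ thus shows that $\tr$ is an action of $K^\flat$, and that
\begin{equation}\label{htau}
\tau(hx)=h\tr\tau(x),\qquad\tau(xh)=\tau(x)\epsilon(h)\qquad(h\in K^\flat,\ x\in K).
\end{equation}
The component of \eqref{hoch} with two arguments, and the normalization of the cochains, give
\begin{equation}\label{meas}
h\tr(a*b)=(h'\tr a)*(h''\tr b),\qquad h\tr1=\epsilon(h)\qquad(h\in K^+).
\end{equation}

Consider the two-sided bar complex $M=R_\gamma\ot K\ot R_\gamma$, with differential
\[
\partial(a\ot x\ot b)=a\ot dx\ot b-a*\tau(x')\ot x''\ot b+(-1)^{|x'|}a\ot x'\ot\tau(x'')*b .
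\]
The first identity of \eqref{dtau} gives $\partial^2=0$. We define
\[
H_\gamma=H^0(M).
\]
For $v$ in $R$ or $A(D)$, let $z_v\in W$ denote any $d_0$-cocycle over $sv$. By Proposition \ref{span}(2),
\begin{equation}\label{zv}
\tau(z_f)=f,\qquad z_X\tr f=\rho(X)f .
\end{equation}

\begin{lem}\label{acyclic}
The complexes $M/\hbar M$ and $K^\ge/\hbar K^\ge$ have cohomology only in degree zero. For the length filtration, $\gr H^0(M/\hbar M)=\Sym_RA(D)$, and $fX_1\cdots X_n$ is represented by $f\ot z_{X_1}\cdots z_{X_n}\ot1$.
\end{lem}

\begin{proof}
The length filtrations are exhaustive and bounded below, so their spectral sequences converge. For $M/\hbar M$, by \eqref{zv}, the first page is the bar complex $R\ot T^c(s\Lambda)\ot R$ of the algebra $\Lambda$ and its quotient $R$. The second page is therefore $\mathrm{Tor}^\Lambda(R,R)$. By the Koszul resolution this is $\Sym_RA(D)$. It lies in total degree zero and is represented by shuffles of elements of $A(D)$. This proves the assertions about $M$.

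The cohomology of $W^{\ge0}$ is $N\oplus s\Lambda^{\ge1}$, where $N=d_0W^{-1}$ lies in degree zero. The first page for $K^\ge/\hbar K^\ge$ is the bar complex of this space. Products are computed in $\Lambda$, so those with a factor in $N$ vanish. The first page is thus a sum of tensor products of copies of $N$ and of $T^c(s\Lambda^{\ge1})$, and it suffices to treat the latter complex.

Write each tensor sign between two letters as $\ot_R(R\ot R)\ot_R$, and let $I$ be the kernel of the multiplication $R\ot R\to R$. It is projective on each side. Filter by the number of places occupied by $I$. This filtration is finite in each total exterior degree. Multiplication across such a place is zero, so the graded pieces are the complexes
\[
Q\ot_RI\ot_RQ\ot_R\cdots\ot_RI\ot_RQ,\qquad Q=\bigoplus_{n\ge1}(s\Lambda^{\ge1})^{\ot_Rn}.
\]
Here $Q$ is the reduced bar complex of $\Lambda$ over $R$. It is $R$-linearly homotopy equivalent to $\Sym^{\ge1}_RA(D)$, placed in degree zero. The lemma follows.
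\end{proof}

We shall use a standard consequence of the perturbation lemma. Suppose that a complex of topologically free $k\hh$-modules has, modulo $\hbar$, cohomology only in degree zero. Then it is the sum of its $H^0$ and a contractible complex, and $H^0$ is topologically free and commutes with reduction modulo $\hbar$. This applies to $H_\gamma$ and to $K^+=H^0(K^\ge)$. It also gives $H^0(K^\ge\ot K^\ge)=K^+\ot K^+$, so $K^+$ is a bialgebra.

\begin{pro}\label{local}
$(H_\gamma,R_\gamma)$ is a topologically free Hopf algebroid. Its reduction modulo $\hbar$ is the enveloping algebra of $A(D)$, and it satisfies \eqref{limit}. It is functorial in $(A,\delta)$ and compatible with restriction.
\end{pro}

\begin{proof}
{\em The product.}
By \eqref{meas}, $R_\gamma$ is a module algebra over $K^+$. So $\tilde H=R_\gamma\ot K^+\ot R_\gamma$ has the following standard Hopf algebroid structure (cf.~\cite{CM}):
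\begin{equation}\label{cm}
(a\ot h\ot b)(a_1\ot x\ot b_1)=a*(h'\tr a_1)\ot h''x\ot(h'''\tr b_1)*b,
\end{equation}
\begin{equation}\label{cop}
\Delta(a\ot x\ot b)=(a\ot x'\ot1)\ot(1\ot x''\ot b),\qquad\epsilon(a\ot x\ot b)=\epsilon(x)\,a*b,
\end{equation}
with $\alpha(a)=a\ot1\ot1$ and $\beta(b)=1\ot1\ot b$. We abbreviate $1\ot h\ot1$ to $h$. The elements of $\tilde H$ are cocycles of $M$. The map $\tilde H\to H_\gamma$ is onto modulo $\hbar$ by Lemma \ref{acyclic}, and hence is onto.

We show that its kernel is an ideal. For this it suffices to extend left and right multiplication by $\alpha(c)$, $\beta(c)$ and $h\in K^+$ to chain maps of $M$. On the left, use \eqref{cm} with any $x\in K$. This commutes with $\partial$ by \eqref{htau} and \eqref{meas}. On the right, send $a\ot x\ot b$ respectively to
\[
a*(x'\tr c)\ot x''\ot b,\qquad a\ot x'\ot(x''\tr c)*b,\qquad a\ot xh\ot b .
\]
The third map commutes with $\partial$ by \eqref{htau}. Put
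\[
e(x)=(dx)\tr c-\tau(x')*(x''\tr c)+(x'\tr c)*\tau(x'').
\]
The commutators of the first two maps with $\partial$ are $a*e(x')\ot x''\ot b$ and $(-1)^{|x'|}a\ot x'\ot e(x'')*b$. They vanish by \eqref{dtau}. Thus $H_\gamma$ is a quotient algebra of $\tilde H$.

\smallskip{\em The coproduct.}
Formulas \eqref{cop} define chain maps $M\to M\ot_{R_\gamma}M$ and $M\to R_\gamma$. Modulo $\hbar$, the length filtration of $M$ has quotients of the form (complex of vector spaces)${}\ot R$, and the cohomology of $M$ is projective over $R$. So the K\"unneth formula holds modulo $\hbar$. It follows that
\[
H_\gamma\ot_{R_\gamma}H_\gamma\longrightarrow H^0(M\ot_{R_\gamma}M)
\]
has topologically free target and is bijective modulo $\hbar$. It is therefore bijective. Hence $\Delta$ and $\epsilon$ descend to $H_\gamma$, and the axioms are inherited from $\tilde H$.

\smallskip{\em The reduction modulo $\hbar$.}
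For a letter $u$ of degree $-1$, the coboundary $\partial(1\ot u\ot1)$ gives
\begin{equation}\label{key}
du=\alpha(\tau u)-\beta(\tau u)\qquad\text{in }H_\gamma .
\end{equation}
Work modulo $\hbar$. Taking $u=z_f$ shows that $\alpha=\beta$. Then \eqref{key} shows that the class $j(X)$ of $z_X$ depends only on $X$. The map $j$ preserves brackets, and $[j(X),\alpha(f)]=\alpha(\rho(X)f)$ by \eqref{zv}. The letter $d_0[z_f|z_X]$ is a cocycle over $s(fX)$, so $\partial(1\ot[z_f|z_X]\ot1)$ gives $j(fX)=\alpha(f)j(X)$.

We obtain an algebra map from the enveloping algebra of $A(D)$ to $H_\gamma/\hbar H_\gamma$. It is bijective by Lemma \ref{acyclic} and the Poincar\'e--Birkhoff--Witt theorem. It preserves $\Delta$ and $\epsilon$ because letters are primitive.

\smallskip{\em The classical limit.}
We have $dz_f=\hbar y$, where $y$ is a cocycle over $s\delta f$. By \eqref{key}, $\alpha(f)-\beta(f)=\hbar y$, which is the first formula of \eqref{limit}.

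For the second, write $\delta X=\sum Y_i\wedge Z_i$. Modulo $\hbar$, the letters $\hbar^{-1}dz_X$ and $\sum d_0[z_{Y_i}|z_{Z_i}]$ are cocycles over $s\delta X$ and $-s\delta X$. Their sum is therefore $-d_0w$ for some $w\in W^0$. So
\[
z_X+\hbar w+\hbar\sum[z_{Y_i}|z_{Z_i}]
\]
is closed modulo $\hbar^2$. Since $H^1(K^\ge)=0$, it agrees modulo $\hbar^2$ with some $h\in K^+$. This $h$ lifts $X$, and
\[
\Delta h-h\ot1-1\ot h\equiv\hbar\sum z_{Y_i}\ot z_{Z_i}\pmod{\hbar^2}.
\]
Thus $\Delta^1X=\sum Y_i\ot Z_i$, as required.

Finally, morphisms of Lie bialgebroids and restrictions induce strict morphisms of $K$ compatible with $\tau$ and $\tr$. Hence they induce morphisms of $H_\gamma$.
\end{proof}

In particular $f*g-g*f=\epsilon\bigl((\alpha f-\beta f)\alpha g\bigr)\equiv\hbar\,\rho(\delta f)g$ modulo $\hbar^2$. Taking $A=TP$, we see that $R_\gamma$ quantizes $\pi$.

Restrict $\gamma$ to the small open subsets of $D$, sheafify modulo each $\hbar^n$, and pass to the limit. We get a sheaf of Hopf algebroids $(\cH_\gamma,\cR_\gamma)$ on $D$, with $\cR_\gamma=(\cO\hh,*)$. Where $A$ is free, lift the Poincar\'e--Birkhoff--Witt monomials to elements $e_I$ in the image of $K^+$, with $e_\emptyset=1$. By flatness,
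\begin{equation}\label{basis}
\cH_\gamma/\hbar^n=\bigoplus_I\alpha(\cR_\gamma/\hbar^n)\,e_I .
\end{equation}
So $(\cH_\gamma,\cR_\gamma)$ is a quantum groupoid on $D$ that quantizes $(A,\delta)$.

\section{Global quantization of Lie bialgebroids}

We first determine how $\cH_\gamma$ depends on $\gamma$. The group $\Gamma=\exp(\hbar\fk^0\hh)$ consists of group-like elements of $T^c\fg\hh$. It acts on lifts by gauge transformations: $g\gamma$ is the lift $g\cdot\gamma\cdot g^{-1}-(d_0g)g^{-1}$. The action is transitive, since two lifts that agree modulo $\hbar^n$ differ at order $n$ by a cocycle of the acyclic complex $\fk$. Let $\Gamma_\gamma$ be the stabilizer of $\gamma$.

\begin{lem}\label{gauge}
Each $g\in\Gamma$ induces an isomorphism $(\cH_\gamma,\cR_\gamma)\to(\cH_{g\gamma},\cR_{g\gamma})$, equal to the identity modulo $\hbar$. These isomorphisms respect composition and morphisms of Lie bialgebroids. There are homomorphisms $a:\Gamma_\gamma\to1+\hbar R_\gamma$, independent of $A$, such that
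\[
c\in\Gamma_\gamma\text{ acts as }\Ad a(c),\qquad a(gcg^{-1})=g\tr a(c).
\]
All of this is compatible with restriction.
\end{lem}

\begin{proof}
Since $\fk\subset W$, we may view $g$ in $K^\flat$. Conjugation by $g$ carries the differential of $K$ defined by $\gamma$ to the one defined by $g\gamma$. Indeed, this holds after projection to $T^c\fg\hh$, and also after projection to $\BB\Lambda\hh$, where $g$ becomes $1$. Applying $\psi$ shows that $g\,\tr$ is an algebra isomorphism $R_\gamma\to R_{g\gamma}$. By \eqref{htau}, the map
\[
a\ot x\ot b\longmapsto g\tr a\ot gxg^{-1}\ot g\tr b
\]
is an isomorphism of bar complexes. It preserves \eqref{cm} and \eqref{cop}. This proves the first two assertions.

An element $c=e^z$ fixes $\gamma$ exactly when $dz=0$. In that case $z=du$ for some $u\in\hbar\fk^{-1}\hh$, by acyclicity. Put $\chi(z)=\tau(u)$. The letter $u$ is unique up to the differential of a letter, which $\tau$ kills by \eqref{dtau}. So $\chi$ is well defined. By \eqref{dtau} again, $z\tr b=\chi(z)*b-b*\chi(z)$. If also $z_1=du_1$, then $[z,z_1]=d[z,u_1]$, and \eqref{htau} gives
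\[
\chi[z,z_1]=z\tr\chi(z_1)=\chi(z)*\chi(z_1)-\chi(z_1)*\chi(z).
\]
Hence $a(e^z)=\exp_*\chi(z)$ defines a group homomorphism. Its equivariance follows from $\tau(gug^{-1})=g\tr\tau(u)$.

We have just seen that $c$ acts on $\cR_\gamma$ as $\Ad a(c)$. Moreover $c\in K^+$, and by \eqref{cm} it acts on $\cH_\gamma$ as conjugation by its own class. By \eqref{key}, this class is
\[
\exp\bigl(\alpha\chi(z)-\beta\chi(z)\bigr)=\alpha(a(c))\,\beta(a(c))^{-1}.\qedhere
\]
\end{proof}

\noindent{\bf Theorem A.} {\em Let $\pi$ be a Poisson structure on $P$. Every Lie bialgebroid over $\pi$ is quantized by a twisted quantum groupoid. One base serves for all of them, and over this base the quantization is a functor.}

\begin{proof}
Cover $P$ by coordinate balls $D_i$, or by affine open sets with \'etale coordinates. Finite intersections of these are small. Choose a lift $\gamma_i$ over each $D_i$, and choose $g_{ij}\in\Gamma$ over $D_{ij}$ with $g_{ij}\gamma_j=\gamma_i$. Then $c_{ijk}=g_{ij}g_{jk}g_{ik}^{-1}$ fixes $\gamma_i$, and
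\[
c_{ijk}\,c_{ikl}=(g_{ij}c_{jkl}g_{ij}^{-1})\,c_{ijl}.
\]
Put $(\cH_i,\cR_i)=(\cH_{\gamma_i},\cR_{\gamma_i})$ and $a_{ijk}=a(c_{ijk})$. Lemma \ref{gauge} gives \eqref{twist}. None of the choices involves $A$, so functoriality follows from Proposition \ref{local} and Lemma \ref{gauge}.
\end{proof}

To remove the twisting we pass to jets. There the functions on $P$ become central, and de Rham cocycles can be used as counterterms. This requires the following fact.

\begin{lem}\label{diff}
In the bases \eqref{basis}, and modulo any power of $\hbar$, the structure maps of $\cH_i$ are given by polydifferential operators. For given input basis elements, only finitely many output components are nonzero. The same holds for the $g_{ij}$, for changes of basis, and for the morphisms of Theorem A.
\end{lem}

\begin{proof}
For the product, this follows from $h\,\alpha(f)=\alpha(h'\tr f)h''$ for $h\in K^+$, the sum being finite modulo $\hbar^n$.

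Write $\beta=\sum\hbar^n\beta_n$, and assume the claim for the terms of order less than $n$. Take the coefficient of $\hbar^n$ in $\beta(f*g)=\beta(g)\beta(f)$ and in $[\alpha(f),\beta(g)]=0$. It follows that $\beta_n(fg)-f\beta_n(g)-g\beta_n(f)$ is bidifferential, with finitely many components. So each component of $\beta_n$ has commutators with functions that are differential operators of bounded order, and is itself a differential operator. All but finitely many components are derivations that vanish on the coordinates, and these are zero.

The tensor square $\cH_i\ot_{\cR_i}\cH_i$ has the basis $e_I\ot e_J$. The canonical map to it sends $(h,\alpha(f)e_J)$ to $\beta(f)h\ot e_J$, and so is bidifferential. The remaining maps are linear with respect to $\alpha$, or semilinear with respect to the differential operator $g_{ij}\tr$. They are therefore differential as well.
\end{proof}

Let $\cJ$ be the sheaf of infinite jets of functions, with its flat connection $\nabla$. In coordinates, $\cJ=\cO[[y]]$ and $\nabla=\sum dx^l(\partial_{x^l}-\partial_{y^l})$. Taylor expansion $f\mapsto f(x+y)$ makes $\Omega^\bullet\ot\cJ$ a resolution of $\cO$. It is exact already on sections over open subsets of a chart. Evaluation at $y=0$ is a left inverse of Taylor expansion. Consequently, the inclusion of total \v Cech complexes for our cover,
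\begin{equation}\label{cech}
\check C(\Omega^\bullet)\longrightarrow\check C(\Omega^\bullet\ot\cJ),
\end{equation}
induces the canonical map $H^\bullet_{dR}(P)\to H^\bullet(P,\cO)$. We use here that the finite intersections are Stein or affine, or that the sheaves are fine.

A polydifferential operator prolongs canonically to a horizontal $\cO$-multilinear operator on $\cJ$: one replaces each coefficient by its Taylor series, and $\partial_x$ by $\partial_y$. Prolongation respects composition, and hence preserves identities. Apply it modulo each $\hbar^n$, using Lemma \ref{diff}. We obtain Hopf algebroids $(J\cH_i,J\cR_i)$ with a flat connection $\nabla$, and horizontal $g_{ij}$ and $a_{ijk}$ that satisfy \eqref{twist}. They are linear over $\cO\hh$. In particular, $\cO\hh$ is central and $\alpha=\beta$ on it, so it acts trivially under $\ad$ and $\Ad$.

Given $b_{ij}\in1+\hbar J\cR_i$ over $D_{ij}$ and $\theta_i\in\hbar\,\Omega^1\ot J\cR_i$ over $D_i$, put
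\begin{gather*}
g'_{ij}=(\Ad b_{ij})g_{ij},\qquad\nabla_i=\nabla+\ad\theta_i,\qquad a'_{ijk}=b_{ij}\,g_{ij}(b_{jk})\,a_{ijk}\,b_{ik}^{-1},\\
\eta_{ij}=\theta_i-g'_{ij}(\theta_j)+(\nabla b_{ij})b_{ij}^{-1},\qquad B_i=\nabla\theta_i+\theta_i^2 .
\end{gather*}
Then, both on $J\cR_i$ and on $J\cH_i$,
\begin{equation}\label{defect}
g'_{ij}g'_{jk}=(\Ad a'_{ijk})g'_{ik},\qquad\nabla_i-g'_{ij}\nabla_j(g'_{ij})^{-1}=\ad\eta_{ij},\qquad\nabla_i^2=\ad B_i .
\end{equation}

\begin{lem}\label{central}
If $H^2_{dR}(P)\to H^2(P,\cO)$ is onto, then $b$ and $\theta$ can be chosen so that $(\log a',\eta,B)$ lies in $\hbar\,\check C^2(\Omega^\bullet)\hh$.
\end{lem}

\begin{proof}
The definitions and \eqref{twist} give the Bianchi identities
\begin{gather*}
\nabla_iB_i=0,\qquad B_i-g'_{ij}(B_j)=\nabla_i\eta_{ij}-\eta_{ij}^2,\qquad a'_{ijk}a'_{ikl}=g'_{ij}(a'_{jkl})a'_{ijl},\\
\eta_{ij}+g'_{ij}(\eta_{jk})-(\Ad a'_{ijk})\eta_{ik}=(\nabla_ia'_{ijk})(a'_{ijk})^{-1}.
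\end{gather*}
Their linearizations are the cocycle conditions in $\check C^2(\Omega^\bullet\ot\cJ)$. Suppose that
\[
(\log a',\eta,B)\equiv\omega+\hbar^nr\pmod{\hbar^{n+1}},
\]
where $\omega$ is a cocycle in $\hbar\,\check C^2(\Omega^\bullet)[\hbar]$. This holds for $n=1$ with $b=1$, $\theta=0$ and $\omega=0$. Since $\omega$ is central and closed, it drops out of the Bianchi identities. They then say that $r$ is a cocycle.

Replace $b_{ij}$ by $(1+\hbar^nu_{ij})b_{ij}$ and $\theta_i$ by $\theta_i+\hbar^nv_i$. This adds to $r$ the element
\[
(u_{ij}+u_{jk}-u_{ik},\ \ v_i-v_j+\nabla u_{ij},\ \ \nabla v_i),
\]
which is an arbitrary coboundary. By hypothesis, \eqref{cech} is onto in degree two cohomology. We can therefore make $r$ a cocycle of $\check C^2(\Omega^\bullet)$, and absorb $\hbar^nr$ into $\omega$. The corrections converge $\hbar$-adically.
\end{proof}

\noindent{\bf Theorem B.} {\em Suppose that $H^2_{dR}(P)\to H^2(P,\cO)$ is onto, and let $\pi$ be a Poisson structure on $P$. There is a sheaf of algebras $\cR$ quantizing $\pi$ such that every Lie bialgebroid over $\pi$ is quantized, functorially, by a quantum groupoid $(\cH,\cR)$ on $P$.}

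\begin{proof}
Choose $b$ and $\theta$ as in Lemma \ref{central}. By \eqref{defect}, the $g'_{ij}$ glue the $(J\cH_i,J\cR_i)$ to a sheaf of Hopf algebroids on $P$. The $\nabla_i$ glue to a flat connection on it, which is compatible with all the structure maps. Let $(\cH,\cR)$ be its horizontal sections.

Modulo $\hbar^n$, filter the de Rham complexes of this connection by powers of $\hbar$. The graded pieces are the jet resolutions of $UA$ and of $\cO$. Hence evaluation at $y=0$, in the bases \eqref{basis}, identifies $\cH$ locally with $UA\hh$ and $\cR$ with $\cO\hh$.

A section $f$ of $\cR$ satisfies $\partial_{y^l}f=\partial_{x^l}f+[\theta_i(\partial_{x^l}),f]$. By induction on the order in $\hbar$, and then on the degree in $y$, each Taylor coefficient of $f$ is a differential operator applied to $f|_{y=0}$. So the product of $\cR$ is locally a star product.

The same filtration shows that the horizontal sections of the tensor square of $J\cH_i$ over $J\cR_i$ form a flat deformation of $UA\ot_\cO UA$. The map from $\cH\ot_\cR\cH$ to this sheaf is bijective modulo $\hbar$, and hence is bijective. The same holds for the tensor cube. So $\Delta$ restricts to $\cH$, and $(\cH,\cR)$ inherits the axioms of a Hopf algebroid.

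Both $\theta_i$ and $\log b_{ij}$ are divisible by $\hbar$, and $\ad$ vanishes modulo $\hbar$. Thus $(\cH,\cR)$ coincides over $D_i$ with $(\cH_i,\cR_i)$ modulo $\hbar^2$, and \eqref{limit} holds. Finally, $b$ and $\theta$ depend only on the base. The prolonged morphisms of Theorem A commute with $g'_{ij}$ and $\nabla_i$, which gives functoriality.
\end{proof}

The Hodge-to-de Rham spectral sequence degenerates for compact K\"ahler manifolds and for smooth proper varieties of characteristic zero. For them the hypothesis of Theorem B holds, and we conclude:

\medskip\noindent{\bf Theorem C.} {\em Every holomorphic Lie bialgebroid on a compact K\"ahler manifold is quantized by a sheaf of Hopf algebroids. The same holds, in the Zariski topology, for every Lie bialgebroid on a smooth proper variety over a field of characteristic zero.}

\medskip\noindent{\bf Remarks.}
(1) Theorem B also applies whenever $H^2(P,\cO)=0$, for instance to Stein manifolds. If $\pi=0$, no hypothesis on $P$ is needed, since one can take $\gamma_i=0$ and $g_{ij}=1$ in Theorem A.

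(2) Once the universal formulas of Section 3 are fixed, the quantization in Theorem A is canonical in the following sense. Any two systems of choices extend to one on the union of the two covers. The two results are then restrictions to subcovers of a single twisted quantum groupoid.

(3) We do not claim an untwisted quantization on arbitrary $P$. Already for a symplectic structure, the first Rozansky--Witten class in $H^2(P,\cO)$ constrains quantization by a sheaf of algebras \cite{NT,BGNT}. Singular bases are also left untreated, since Proposition \ref{span} uses the projectivity of the tangent module.

\end{document}
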